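\documentclass{article}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{model}[theorem]{Model}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ID}{\operatorname{ID}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\hF}{\widehat F}
\newcommand{\hK}{\widehat K}

\begin{document}

\title{Exact Selective Inference Without Gaussian Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Each of $n$ unknown means is observed once, with independent errors from a known distribution $F$, and an arbitrary algorithm picks a linear contrast to study. For Gaussian $F$ there are intervals with exact coverage given the choice. Outside a few special families, the guarantees for other $F$ have been asymptotic and have restricted the algorithm or the dimension. We remove these restrictions. First, one observation can be split by added noise into two exactly independent observations of the same mean if and only if $\sum_j\sqrt{F[j,j+1)}<\infty$. This yields exact selective intervals, of length bounded in $n$ when $F$ has more than three moments. Second, for light-tailed $F$ we find the least noise that must be added before selection for bounded length to be possible. The threshold is determined by the real zeros of the characteristic function. It is zero for Gaussian, Laplace and logistic errors. For uniform errors it equals the error variance, and below it every valid method can be forced to give intervals of length of order $\sqrt n$. Third, for a class containing all light-tailed infinitely divisible laws, an arbitrarily small amount of noise makes the selected contrast the natural parameter of an exact one-parameter exponential family, so that data carving applies. Finally, if $F$ must be learned from $N$ control measurements, the worst-case length has order $1+\sqrt{n/N}$.
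\end{abstract}

\section{Introduction}

An analyst who lets the data suggest a question does two things with them:
\begin{description}
\item[1. Selection:] she uses the data to choose a parameter;
\item[2. Inference:] she reports an interval for that parameter.
\end{description}
\citet{fst} proposed that the interval should cover conditionally on the choice, and showed how to achieve this optimally in exponential families. Their central application is the model
\begin{equation}\label{eq:model}
Y_i=\mu_i+\eps_i,\qquad \eps_1,\dots,\eps_n\ \text{i.i.d. from } F,\qquad \mu\in\R^n,
\end{equation}
with $F$ Gaussian and a selected target $\eta'\mu$. This model underlies inference after variable selection, changepoint detection and clustering. For other $F$ it is in general not an exponential family, and $n-1$ nuisance parameters stand in the way.

Those authors cautioned that a Gaussian approximation which is adequate before conditioning may be poor afterwards. Much later work has sought conditions under which the approximation survives. We ask instead whether one can do without it, for every selection rule and in every dimension.

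For $F=N(0,\sigma^2)$ there is a familiar way to handle every rule at once. If $\omega_i\sim N(0,v)$, then $Y+\omega$ and $Y-(\sigma^2/v)\,\omega$ are independent, so one can select with the first and infer with the second \citep{tian18,rasines}. Adding and subtracting multiples of the same noise gives independence only in the Gaussian case, by the Darmois--Skitovich theorem \citep{klr}. But the two noises need not be proportional.

\begin{example}[Laplace Errors]\label{ex:laplace}
Let $F$ be Laplace with scale $1$, and fix $\rho\in(0,1)$. Draw independent Laplace variables $L_1,L_2$ with scales $1/\rho$ and $1/(1-\rho)$, and set
\[
(\omega,\omega')=\begin{cases}
(0,\ L_2)&\text{with probability }\rho^2,\\
(L_1,\ 0)&\text{with probability }(1-\rho)^2,\\
(L_1,\ -\operatorname{sign}(L_1)|L_2|)&\text{with probability }2\rho(1-\rho).
\end{cases}
\]
Summing over the three cases gives
\[
\E\, e^{is\omega+it\omega'}=\frac{1+(s+t)^2}{(1+s^2/\rho^2)\,(1+t^2/(1-\rho)^2)}.
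\]
The numerator is the reciprocal of $\E\, e^{i(s+t)\eps}$. Hence $Y_i+\omega$ and $Y_i+\omega'$ are \emph{independent} Laplace observations of $\mu_i$, with scales $1/\rho$ and $1/(1-\rho)$. Whatever is done with the first, the second gives exact inference afterwards.
\end{example}

\subsection{Splitting and Carving a Single Observation}

We show that Example~\ref{ex:laplace} is typical, and we identify the exceptions. Write $\hF(s)=\E\, e^{is\eps}$. Two features of $F$ matter.

Its \emph{tails} decide whether an observation can be split at all. Theorem~\ref{thm:split} gives a necessary and sufficient condition. It holds for every law with more than one moment, whether continuous, discrete or singular, and it fails for the Cauchy law.

The \emph{zeros} of $\hF$ decide how much the selection stage may see. Theorem~\ref{thm:threshold} shows that, for light-tailed $F$, the critical variance of the noise added before selection is
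\begin{equation}\label{eq:vstar}
v^*(F)=\inf\big\{\Var(K):\ K\text{ a probability law with }\hK(\xi)=0\text{ at every real zero $\xi$ of }\hF\big\}.
\end{equation}
Above $v^*$, intervals of bounded length are valid after every rule. Below it, no method can keep the length from growing as a power of $n$. This obstruction is invisible in the Gaussian theory, where $v^*=0$.

Splitting discards whatever information the selection rule left unused. Data carving recovers that information in the Gaussian case, and Theorem~\ref{thm:carve} extends it, with exact coverage, to a broad class of non-Gaussian laws.

\subsection{Outline}

Section~\ref{sec:problem} sets up the problem and reviews earlier work. Section~\ref{sec:split} characterizes the laws that can be split, and Section~\ref{sec:tradeoff} establishes the threshold~\eqref{eq:vstar}. Section~\ref{sec:carve} treats carving, Section~\ref{sec:unknown} treats unknown $F$, and Section~\ref{sec:discussion} lists what remains open. Two proofs are placed in the appendices.

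\section{The Problem of Selective Inference with Additive Errors}\label{sec:problem}

\subsection{Example: Regression with a Fixed Design}

Let $X$ be any $n\times p$ matrix, and let $M$ be a set of linearly independent columns chosen from the data. The least-squares coefficients $X_M^\dagger\mu$ are meaningful whether or not a linear model holds \citep{berk}. Each of them is a multiple of $\eta'\mu$ for a unit vector $\eta$ that depends on $M$. So are the jump at an estimated changepoint and the difference between two estimated clusters. We therefore work directly with $\eta$. None of our results involves $X$, $p$ or $|M|$.

\subsection{Selective Confidence Intervals}

The selection stage sees
\[
W=Y+\omega,\qquad \omega_1,\dots,\omega_n\ \text{i.i.d. from a law $K$, independent of $\eps$}.
\]
A \emph{selection rule} is any measurable function of $W$ and of independent random numbers that returns a unit vector $\eta\in\R^n$. The inference stage sees $(Y,W,\eta)$, may draw further random numbers, and returns an interval $C$. The interval has \emph{selective coverage} if
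\[
\P_\mu(\eta'\mu\in C\mid\eta)\ge1-\alpha\quad\text{almost surely, for all }\mu\in\R^n.
\]
Coverage given $(W,\eta)$ is a stronger property, and marginal coverage is a weaker one. Our lower bounds assume only marginal coverage, and they allow $C$ to depend on the rule.

One simple rule will appear in all of the negative results. Given $\xi>0$ and a phase $\varphi$, the \emph{cosine rule} draws the signs $\sqrt n\,\eta_i\in\{-1,1\}$ independently given $W$, with means $\cos(\xi W_i+\varphi)$. It divides the observations into two groups and asks for the contrast between them.

\subsection{Conceptual Questions}

\subsubsection{Why not hold out some of the observations?}

Splitting the sample in the manner of \citet{cox} leaves no fresh observation of $\mu_i$ for the indices used in selection. Without further structure on $\mu$, it says nothing about a contrast that involves those indices.

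\subsubsection{Does the central limit theorem not suffice?}

It does not. Let $F$ have mean zero and variance $\sigma^2$, take $K=N(0,v)$, and use the Gaussian recipe $V=Y-(\sigma^2/v)\omega$. At $\mu=0$,
\[
\E\big[V_i\,e^{i\xi W_i}\big]=-i\,\hK(\xi)\,\big\{\hF'(\xi)+\sigma^2\xi\,\hF(\xi)\big\}.
\]
This vanishes for all $\xi$ only if $F=N(0,\sigma^2)$. For any other $F$, some cosine rule gives $\eta'V$ a mean of order $\sqrt n$ and a bounded variance. The coverage of the usual interval then tends to zero, although every $|\eta_i|$ equals $n^{-1/2}$.

\subsection{Prior Work}

Exact conditional inference in~\eqref{eq:model} with Gaussian errors is due to \citet{lee} and \citet{fst}, and \citet{tian18} introduced additive randomization. For non-Gaussian errors, \citet{tian17}, \citet{trtw}, \citet{panigrahi}, \citet{rasines} and \citet{perry} justify Gaussian procedures asymptotically, under conditions on the selection rule or on the dimension. \citet{trtw} also show that validity can fail when the dimension grows. \citet{liu} allow a black-box rule that acts on a vector of asymptotically normal statistics. See \citet{review} for a recent survey.

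The closest work to Section~\ref{sec:split} is data thinning \citep{neufeld,dharamshi}. It produces independent parts from which $Y$ can be recovered. That requirement makes thinning lossless, but confines it to special families. We drop the requirement. Data fission \citep{leiner} drops independence instead and works with the conditional likelihood, which in~\eqref{eq:model} generally involves all $n$ means. \citet{dzw} add external noise and orthogonalize one part against the other under a null hypothesis.

Several of our tools are borrowed. Comparing location experiments by convolution is classical \citep{torgersen}. Kernels with compactly supported Fourier transform, and the loss of identifiability when $\hF$ vanishes, come from deconvolution \citep{carroll,devroye}. \citet{lou} use signed inverse kernels to convert one location family approximately into another. The series in the proof of Theorem~\ref{thm:split} follows the standard proof of Wiener's lemma. The estimator in Theorem~\ref{thm:threshold}(a) is in the spirit of Robbins's $u,v$ method \citep{zhang}. To our knowledge, the characterization of splittable laws, the threshold~\eqref{eq:vstar} and the exact carving construction are new.

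\section{Which Error Laws Can Be Split?}\label{sec:split}

A \emph{split} of $F$ is a random pair $(\omega,\omega')$, independent of $\eps\sim F$, for which $\eps+\omega$ and $\eps+\omega'$ are independent. We call their laws $H_1$ and $H_2$ the \emph{parts}. In terms of the law $q$ of the pair, the requirement is
\begin{equation}\label{eq:split}
\widehat q(s,t)\,\hF(s+t)=\widehat H_1(s)\,\widehat H_2(t)\qquad\text{for all }s,t.
\end{equation}
One can try to solve for $\widehat q$ by division. The difficulty is to make $q$ nonnegative.

\subsection{A Family of Kernels}

Write $\jb x=1+|x|$, so that $\jb{x+u}\le\jb x\jb u$. Fix an even Schwartz probability density $\psi$ whose Fourier transform is supported in $[-1,1]$. For example, normalize the square of the inverse transform of an even smooth bump on $[-\frac12,\frac12]$. For $m>1$, let $k_m$ be the probability density proportional to $\jb\cdot^{-m}*\psi$.

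The density $k_m$ is positive and bounded, it has moments of all orders below $m-1$, and $\widehat k_m$ is supported in $[-1,1]$. If $k$ is the convolution of $k_m$ with any finite nonnegative measure, then submultiplicativity of $\jb\cdot$ gives
\begin{equation}\label{eq:slow}
\jb u^{-m}k(x)\le k(x-u)\le\jb u^{m}k(x),\qquad\text{and hence}\qquad
|\gamma*k|\le k\int\jb u^m|\gamma(u)|\,du
\end{equation}
for any function $\gamma$. The compact spectrum lets us divide by $\hF$ using only low frequencies. The bounds~\eqref{eq:slow} let us control the result pointwise.

\subsection{The Characterization}

\begin{theorem}[Existence of Splits]\label{thm:split}
Let $F$ be any law on $\R$, let $p_j=F[j,j+1)$, and let $r_1,r_2\ge0$. Then $F$ has a split whose parts have finite absolute moments of orders $r_1$ and $r_2$ if and only if
\begin{equation}\label{eq:cond}
\sum_{j\in\mathbb Z}\jb j^{(r_1+r_2)/2}\sqrt{p_j}<\infty .
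\end{equation}
When~\eqref{eq:cond} holds, the parts can be chosen to have densities.
\end{theorem}

\begin{proof}
Put $r=(r_1+r_2)/2$.

\emph{Necessity.} Choose integers $a,b$ with $c=\P(\lfloor\omega\rfloor=a,\lfloor\omega'\rfloor=b)>0$. The two independence properties give
\[
c\,p_j\le H_1[j+a,\,j+a+2)\cdot H_2[j+b,\,j+b+2).
\]
Take square roots, multiply by $\jb j^{r}$, sum over $j$, and apply the Cauchy--Schwarz inequality.

\emph{Sufficiency, step 1: on a large scale, $F$ is nearly a point mass.} Let $\chi$ be a real Schwartz function with $\widehat\chi=1$ on $[-2,2]$. Let $F_\tau$ be the law of $\eps/\tau$, and put $\nu=\chi-\chi*F_\tau$. Define
\[
\|\phi\|_*=\sum_j\jb j^r\Big(\int_j^{j+1}|\phi|\Big)^{1/2},
\]
which is countably subadditive. We claim that $\|\nu\|_*\to0$ as $\tau\to\infty$.

Fix $J$ and let $\tau\ge J+1$. In $\nu(x)=\int\{\chi(x)-\chi(x-u/\tau)\}F(du)$, divide the range of integration into $[-J,J+1)$ and the cells $[l,l+1)$ with $|l|>J$. The first piece is at most $\frac{J+1}{\tau}\sup_{|z|\le1}|\chi'(x-z)|$ in absolute value, so it contributes $O(\sqrt{(J+1)/\tau})$ to $\|\nu\|_*$. Cell $l$ is at most
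\[
c_1\,p_l\,\big\{\jb x^{-2r-4}+\jb{x-l/\tau}^{-2r-4}\big\}
\]
in absolute value, so it contributes at most $c_2\jb l^r\sqrt{p_l}$. Here $c_1$ and $c_2$ depend only on $\chi$ and $r$. Let $\tau\to\infty$ and then $J\to\infty$. The claim follows from~\eqref{eq:cond}.

Fix $m>1+\max(r_1,r_2)$, put $\delta=2^{-m-2}$, and choose $\tau$ with $\|\nu\|_*\le\delta$.

\emph{Step 2: construction of the parts.} Let $\nu_j=\int_j^{j+1}|\nu|$. For $i=1,2$, let $a_i$ be the measure on $\mathbb Z$ with masses $a_i(j)=\jb j^{r-r_i}\sqrt{\nu_j}$. Then
\[
a_1(j)\,a_2(j)=\nu_j\qquad\text{and}\qquad\sum_j\jb j^{r_i}a_i(j)\le\delta .
\]
Let $h_i$ be the probability density proportional to $\sum_{l\ge0}(2\delta)^{-l}\,a_i^{*l}*k_m$. The weight $\jb\cdot^{r_i}$ is submultiplicative, so the series converges and $h_i$ has a finite moment of order $r_i$. Moreover $\widehat h_i$ is supported in $[-1,1]$, $h_i$ satisfies~\eqref{eq:slow}, and $a_i*h_i\le2\delta\,h_i$.

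Put $\phi(x,y)=h_1(x)h_2(y)$. Applying~\eqref{eq:slow} within each cell,
\begin{align}
\int\phi(x-u,y-u)\,|\nu(u)|\,du
&\le4^m\sum_j a_1(j)h_1(x-j)\cdot a_2(j)h_2(y-j)\nonumber\\
&\le4^m\,(a_1*h_1)(x)\,(a_2*h_2)(y)\;\le\;\tfrac14\,\phi(x,y).\label{eq:contract}
\end{align}

\emph{Step 3: inversion.} Define the operator $D$ by $Df(x,y)=\int f(x-u,y-u)\,\nu(u)\,du$. By~\eqref{eq:contract} and induction, $|D^l\phi|\le4^{-l}\phi$. Therefore $q=\sum_{l\ge0}D^l\phi$ satisfies
\[
\tfrac23\,\phi\le q\le\tfrac43\,\phi\qquad\text{and}\qquad q-Dq=\phi .
\]
In particular, $q$ is positive and integrable. The operator $D$ multiplies Fourier transforms by $\widehat\nu(s+t)$, so $\widehat q$ vanishes outside $[-1,1]^2$. On that square, $1-\widehat\nu(s+t)=\hF_\tau(s+t)$. Hence
\[
\widehat q(s,t)\,\hF_\tau(s+t)=\widehat h_1(s)\,\widehat h_2(t)\qquad\text{for all }s,t.
\]
At $s=t=0$ this says that $q$ integrates to one. So $q$ is the density of a split of $F_\tau$, and multiplying the pair by $\tau$ gives a split of $F$.
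\end{proof}

By Cauchy--Schwarz, \eqref{eq:cond} holds whenever $F$ has a finite moment of some order above $r_1+r_2+1$. For Student's $t$ with $d$ degrees of freedom, it holds exactly when $r_1+r_2<d-1$. Thus the Cauchy law has no split. The $t_5$ errors in the simulations of \citet{fst} have a split with $r_1=1$ and $r_2=2$.

\begin{corollary}[Exact Selective Intervals]\label{cor:exact}
Suppose $\sum_j\sqrt{p_j}<\infty$. There are a law $K$ and an interval $C$ such that
\[
\P_\mu(\eta'\mu\in C\mid W,\eta)=1-\alpha
\]
for every $n$, every $\mu$ and every selection rule. If $F$ has a finite moment of some order above three, the length of $C$ can be bounded by a constant depending only on $F$ and $\alpha$.
\end{corollary}

\begin{proof}
Apply a split independently to each coordinate, and put $W=Y+\omega$ and $V=Y+\omega'$. Then $V-\mu$ has law $H_2^{\otimes n}$ and is independent of $(W,\eta)$. Let $z_-$ and $z_+$ be the $\alpha/2$ and $1-\alpha/2$ quantiles of the continuous variable $\eta'Z$, where $Z\sim H_2^{\otimes n}$ and $\eta$ is held fixed. Take $C=[\eta'V-z_+,\ \eta'V-z_-]$. Under the moment condition we may use $r_1=0$ and $r_2=2$. Chebyshev's inequality then bounds the length by $2\sqrt{2\Var(H_2)/\alpha}$.
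\end{proof}

\section{The Selection--Inference Tradeoff}\label{sec:tradeoff}

Theorem~\ref{thm:split} may add a great deal of noise to both parts. We now ask how little the selection stage must bear. Throughout this section $F$ has mean zero and variance $\sigma^2\in(0,\infty)$. We fix an even smooth function $\chi_0$ that equals one on $[-1,1]$ and is supported in $[-2,2]$.

\subsection{Laws Without Zeros}

\begin{proposition}[Splitting with Little Noise]\label{prop:light}
Suppose $F$ has moments of all orders and $\hF$ has no real zero. For every $v>0$, there is a split with $\Var(\omega)\le v$ whose second part has a density and a finite variance.
\end{proposition}

\begin{proof}
After a change of units, we may assume $\Var(k_4)\le v$. As $\tau\to\infty$, the function
\[
\chi_0(s)\chi_0(t)\,\big\{\hF(s)/\hF(s+t/\tau)-1\big\}
\]
tends to zero uniformly, along with all its derivatives. It has fixed compact support and Hermitian symmetry. It is therefore the transform of a real function $\gamma_\tau$ that tends to zero in the Schwartz space.

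Put $\phi(x,y)=k_4(x)k_4(y)$. By~\eqref{eq:slow} in each variable, $|\gamma_\tau*\phi|\le\phi$ for large $\tau$. So $q=\phi+\gamma_\tau*\phi$ is nonnegative, and
\[
\widehat q(s,t)=\widehat k_4(s)\,\widehat k_4(t)\,\hF(s)/\hF(s+t/\tau).
\]
Setting $t=0$ shows that $q$ is a probability density with first marginal $k_4$. Let $(\omega,\omega'/\tau)\sim q$. The joint characteristic function of $(\eps+\omega,\eps+\omega')$ is
\[
\hF(s+t)\,\widehat q(s,\tau t)=\hF(s)\widehat k_4(s)\cdot\widehat k_4(\tau t),
\]
which has the product form~\eqref{eq:split}.
\end{proof}

\subsection{The Threshold}

\begin{theorem}[Least Randomization]\label{thm:threshold}
Suppose $F$ has a finite moment generating function near zero, and let $\alpha\le0.1$.
\begin{itemize}
\item[(a)] If $v>v^*(F)$, there are a law $K$ with $\Var(K)\le v$, a bounded function $g$ and a constant $B$ such that
\[
C=\sum_i\eta_i\{Y_i-g(\omega_i)\}\ \pm\ B/\sqrt\alpha
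\]
has coverage at least $1-\alpha$ given $(W,\eta)$, for every $n$, every $\mu$ and every selection rule.
\item[(b)] If $v<v^*(F)$, there are $c>0$ and an integer $d\ge1$ such that the following holds for all large $n$. For every $K$ with $\Var(K)\le v$ there is a cosine rule under which every interval with marginal coverage at least $1-\alpha$ satisfies
\[
\sup_\mu\ \P_\mu\big(\mathrm{length}(C)\ge c\,n^{1/(2d)}\big)\ge\tfrac12 .
\]
If all real zeros of $\hF$ are simple, one can take $d=1$.
\end{itemize}
\end{theorem}

Under the hypothesis, $\hF$ is real-analytic, so its real zeros are isolated and have finite order. Part (a) needs less than independence. It is enough that $Y_i-g(\omega_i)$ be unbiased given $W_i$. The elementary instance is $K=F$ with $g(\omega)=\omega$, where $\E[\eps-\omega\mid\eps+\omega]=0$ by exchangeability.

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(a)]
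Choose $K_0$ with variance below $v$ whose transform vanishes at the zeros of $\hF$. After a change of units, $\Var(K_0)+\Var(k_4)\le v$.

Only finitely many zeros of $\hF$ lie in $[-2,2]$. Any finite list of expectations under a probability law can be matched by a finitely supported probability law \citep{richter}. So there is a finitely supported $K_1$, with the same first two moments as $K_0$, whose transform vanishes at those zeros. Let $K$ have density $k=K_1*k_4$.

The poles of $\hF'/\hF$ are simple, and those in $[-2,2]$ are cancelled by zeros of $\hK_1$. Hence
\begin{equation}\label{eq:gamma}
\widehat\gamma=-i\,\chi_0\,\hK_1\,\hF'/\hF
\end{equation}
is smooth, compactly supported and Hermitian, and $\gamma$ is a real Schwartz function. Define $g=(\gamma*k_4)/k$. By~\eqref{eq:slow}, $|\gamma*k_4|$ is at most a constant times $k_4$, and $k_4$ is at most a constant times $k$. So $g$ is bounded.

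The transform of the measure $u\,F(du)$ is $-i\hF'$, and~\eqref{eq:gamma} gives $-i\hF'\,\widehat k=\hF\,\widehat{gk}$. Inverting,
\[
\int\{u-g(x-u)\}\,k(x-u)\,F(du)=0\quad\text{for all }x .
\]
Given $\eps+\omega=x$, the law of $\eps$ is proportional to $k(x-u)F(du)$. The last display therefore says that $\E[\eps-g(\omega)\mid\eps+\omega]=0$. Also, by~\eqref{eq:slow},
\begin{equation}\label{eq:condvar}
\E[\eps^2\mid\eps+\omega=x]\le\frac{\E[\eps^2\jb\eps^4]}{\E[\jb\eps^{-4}]}\quad\text{for all }x.
\end{equation}
Thus, given $(W,\eta)$, the variables $\eps_i-g(\omega_i)$ are independent, with mean zero and variance at most a constant $B^2$. Chebyshev's inequality completes the proof.
\end{proof}

Part (b) rests on a two-prior argument, which we state separately because it is used again in Section~\ref{sec:unknown}.

\begin{lemma}[Two Priors]\label{lem:two}
Suppose two priors on the unknown parameters give laws $\P_0,\P_1$ under which the observed data are within total variation distance $0.15$. Suppose $\eta'\eps$ has variance at most $\sigma^2$ under both, and that its two means differ by $\Delta$. If $C$ covers $\eta'\mu$ with probability at least $0.9$ under both, then $\P_0(\mathrm{length}(C)\ge\Delta-8\sigma)>1/2$.
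\end{lemma}

\begin{proof}
The interval $\eta'Y-C$ is a function of the observed data, and it contains $\eta'\eps$ whenever $C$ covers. Let $E_j$ be the event that it comes within $4\sigma$ of $\E_j[\eta'\eps]$. By Chebyshev's inequality, $\P_j(E_j)\ge0.9-1/16$. Hence $\P_0(E_0\cap E_1)\ge2(0.9-1/16)-0.15-1=0.525$.
\end{proof}

\begin{proposition}[Lower Bound at One Frequency]\label{prop:lower}
Let $K$ be any law, $\xi>0$ and $\alpha\le0.1$. There is a cosine rule under which every interval with marginal coverage at least $1-\alpha$ has, for some $\mu$ and with probability at least $1/2$, length at least
\[
\frac{|\hK(\xi)\,\hF'(\xi)|}{2n^{-1/2}+6\,|\hF(\xi)|}-8\sigma .
\]
\end{proposition}

\begin{proof}
Choose $\varphi$ so that $e^{i\varphi}\,\E[\eps\,e^{i\xi(\eps+\omega)}]=|\hK(\xi)\hF'(\xi)|$, and put $a=(1+3\sqrt n\,|\hF(\xi)|)^{-1}$. Let $\pi_0$ be the uniform density on $[0,2\pi J/\xi]$, with $J$ an integer, and let $\pi_1(x)=\pi_0(x)(1+a\cos\xi x)$. Under $\P_j$, draw the $\mu_i$ independently from $\pi_j$.

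Under either law, $\eta'\eps$ is a sum of $n$ i.i.d.\ terms with second moment $\sigma^2/n$, so its variance is at most $\sigma^2$. Its mean is $\sqrt n\,\E_j[\eps_1\cos(\xi W_1+\varphi)]$. Integrating $\mu_1$ over whole periods, the mean is $0$ under $\P_0$, and under $\P_1$ it is
\[
\tfrac12a\sqrt n\;\E[\eps\cos(\xi(\eps+\omega)+\varphi)]=\frac{|\hK(\xi)\hF'(\xi)|}{2n^{-1/2}+6|\hF(\xi)|}.
\]

Under $\P_1$, the density of $Y_1$ is $\int\pi_0(y-u)\{1+a\cos\xi(y-u)\}F(du)$. Under $\P_0$ it is the same expression with $a=0$. Replacing $\pi_0(y-u)$ by $\pi_0(y)$ changes each density by at most $2\,\E\|\pi_0(\cdot-\eps)-\pi_0\|_1$ in $L^1$, and this tends to zero as $J\to\infty$. The resulting densities are
\[
\pi_0(y)\qquad\text{and}\qquad\pi_0(y)\big\{1+a\operatorname{Re}(e^{i\xi y}\hF(-\xi))\big\}.
\]
The $\chi^2$ divergence of the second from the first is $a^2|\hF(\xi)|^2/2\le1/(18n)$. Their $n$-fold products are therefore within total variation distance $\frac12(e^{1/18}-1)^{1/2}<0.12$. For large $J$, the two laws of $Y$ are within $0.15$. The remaining data have the same conditional law given $Y$ under both priors. Now apply Lemma~\ref{lem:two}.
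\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}(b)]
Translating $K$ does not change $|\hK|$, so we may assume $K$ is centered. The centered laws with variance at most $v$ form a weakly compact set. Since $v<v^*$, each of them has $\hK(\xi)\ne0$ at some positive zero $\xi$ of $\hF$. By compactness, there are zeros $\xi_1,\dots,\xi_l$ and $c_0>0$ with $\max_j|\hK(\xi_j)|\ge c_0$ for every such $K$.

Given $K$, take $j$ attaining the maximum, let $d_j$ be the order of the zero $\xi_j$, and put $\xi=\xi_j+n^{-1/(2d_j)}$. Since $|\hK'|\le\sqrt v$, we have $|\hK(\xi)|\ge c_0/2$ for large $n$. Also $|\hF(\xi)|\asymp n^{-1/2}$ and $|\hF'(\xi)|\asymp n^{-1/2+1/(2d_j)}$. Proposition~\ref{prop:lower} gives the result with $d=\max_jd_j$.
\end{proof}

Taking $K=F$ in~\eqref{eq:vstar} shows that $v^*\le\sigma^2$. If $\hF$ has no zeros, then $v^*=0$. If it has a zero $\xi$, then $v^*\ge\pi^2/(4\xi^2)$, because any admissible centered $K$ has $\E\cos(\xi\omega)=0$ and $\cos x\ge\pi/4-x^2/\pi$ for all $x$. So a light-tailed law tolerates arbitrarily little randomization exactly when its characteristic function never vanishes.

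\begin{example}[Uniform Errors]
Let $F$ be uniform on $[-1,1]$. The zeros of $\hF(s)=(\sin s)/s$ are the nonzero multiples of $\pi$, and all are simple. If $\hK$ vanishes at all of them, then $\omega-\E\omega$ is uniform modulo $2$, so $\Var(\omega)\ge1/3$. Hence $v^*=\sigma^2$.

The selection stage must therefore accept at least a doubling of the error variance. Otherwise the worst-case length has order $\sqrt n$, no better than the trivial bound $|\eta'\eps|\le\sqrt n$. The shape of the noise matters as well. Proposition~\ref{prop:lower} with $\xi=\pi$ gives the lower bound $\sqrt n\,|\hK(\pi)|/(2\pi)-8\sigma$. So Gaussian, Laplace and logistic randomization fail at every fixed variance, whatever method of inference follows them.
\end{example}

\section{Data Carving Without Gaussian Errors}\label{sec:carve}

The intervals above remain valid given all of $W$. They need no knowledge of the rule, but they pay the full price of randomization even when the rule was certain to return $\eta$. In this section the rule is known and has countably many possible outputs. We fix a unit vector $\eta$, put $\theta=\eta'\mu$, and condition on the event $A$ that $\eta$ is selected, where $\P(A)>0$.

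For $s\in\R$, let $e_s(x)=(e^{isx}-1-isx)/x^2$, with $e_s(0)=-s^2/2$. For a finite nonnegative measure $G$, let $\ID(G)$ be the law with characteristic function $\exp\int e_s\,dG$. By Kolmogorov's representation, these are the infinitely divisible laws with mean zero and finite variance. The variance is $G(\R)$, and $\ID(G_1)*\ID(G_2)=\ID(G_1+G_2)$.

\begin{model}\label{mod:qid}
The error law is nondegenerate and satisfies $\hF(s)=\exp\int e_s\,d\Lambda$, where $\Lambda$ is a finite \emph{signed} measure with $\int e^{c|x|}\,d|\Lambda|<\infty$ for some $c>0$.
\end{model}

These are quasi-infinitely divisible laws \citep{lindner}. The model contains every centered infinitely divisible law with a moment generating function near zero, including the Gaussian, Laplace, logistic, gamma and Gumbel laws. It also contains every centered, finitely supported lattice law whose transform has no real zero, since $(\log\hF)''$ is then periodic and analytic. In all cases $\Lambda(\R)=\sigma^2$.

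\subsection{An Exponential Family in Any Direction}

Fix $b\in(0,c/2)$ before selection, and write $\beta(x)=e^{b|x|}-1$. Define
\[
\Lambda_0=\Lambda+\beta|\Lambda|,\qquad G_\lambda=e^{\lambda x}\Lambda_0-\Lambda,\qquad\overline G=2e^{b|x|}\beta|\Lambda|,\qquad
\kappa(\lambda)=\int\frac{e^{\lambda x}-1-\lambda x}{x^2}\,d\Lambda_0 .
\]
The selection noise is $K=\ID(\overline G)$. Its variance $v_b=\overline G(\R)$ tends to zero with $b$.

\begin{lemma}[Tilting by Adding Noise]\label{lem:tilt}
There is a law $\Gamma$ with cumulant generating function $\kappa$, and for each $|\lambda|\le b$ there are laws $P_\lambda$ and $Q_\lambda$, such that
\[
(F*P_\lambda)(dx)=e^{\lambda x-\kappa(\lambda)}\,\Gamma(dx)\qquad\text{and}\qquad P_\lambda*Q_\lambda=K .
\]
The law $P_\lambda$ has mean $\kappa'(\lambda)$ and variance at most $v_b$, and $\sigma^2\le\kappa''(\lambda)\le\sigma^2+v_b$.
\end{lemma}

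\begin{proof}
We have $G_\lambda=(e^{\lambda x}-1)\Lambda+e^{\lambda x}\beta|\Lambda|$. For $|\lambda|\le b$, checking the two signs of $\lambda x$ gives $|e^{\lambda x}-1|\le e^{\lambda x}\beta(x)$. Hence $0\le G_\lambda\le\overline G$. Let $P_\lambda$ be $\ID(G_\lambda)$ shifted by $\kappa'(\lambda)$, and let $Q_\lambda$ be $\ID(\overline G-G_\lambda)$ shifted by $-\kappa'(\lambda)$. Their convolution is $K$.

Put $\Gamma=F*P_0$, whose characteristic function is $\exp\int e_s\,d\Lambda_0=e^{\kappa(is)}$. This extends analytically to the strip $|\operatorname{Im}s|<c-b$. A characteristic function with such an extension is given by its Fourier integral throughout the strip \citep[Chapter~7]{lukacs}. So $\kappa$ is the cumulant generating function of $\Gamma$ on a neighborhood of $[-b,b]$. The tilt of $\Gamma$ by $e^{\lambda x}$ has log characteristic function
\[
\kappa(\lambda+is)-\kappa(\lambda)=is\,\kappa'(\lambda)+\int e_s(x)\,e^{\lambda x}\,d\Lambda_0=is\,\kappa'(\lambda)+\int e_s\,d(\Lambda+G_\lambda),
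\]
which is that of $F*P_\lambda$. Finally, $\kappa''(\lambda)=\int e^{\lambda x}d\Lambda_0=\sigma^2+G_\lambda(\R)$.
\end{proof}

The lemma lets us divide the noise that was already added in many different ways. After selection, we choose one of them at random:
\begin{enumerate}
\item Draw $T$ uniformly from $[-R,R]$, where $R=b/\|\eta\|_\infty$.
\item For each $i$, draw $\zeta_i$ from the conditional law of $\zeta$ given $\zeta+\zeta'=\omega_i$, where $\zeta\sim P_{T\eta_i}$ and $\zeta'\sim Q_{T\eta_i}$ are independent.
\item Set $U=Y+\zeta$.
\end{enumerate}
Let $h(t,u)$ be the probability that the rule returns $\eta$ when it is run on $u+\zeta'$, with independent $\zeta'_i\sim Q_{t\eta_i}$. This function involves no unknown parameter. Write $\Psi(t)=\sum_i\kappa(t\eta_i)$.

\begin{theorem}[Exact Data Carving]\label{thm:carve}
Assume Model~\ref{mod:qid}.
\begin{itemize}
\item[(a)] For every $n$, every $\mu$ and every selection rule, the conditional law of $T$ given $U$ and $A$ has density proportional to
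\begin{equation}\label{eq:expfam}
e^{-\theta t}\,\exp\{t\,\eta'U-\Psi(t)\}\,h(t,U),\qquad|t|\le R .
\end{equation}
Let $\Pi(\theta)$ be its distribution function evaluated at $T$. Then $C=\{\theta:\alpha/2\le\Pi(\theta)\le1-\alpha/2\}$ is an interval, and $\P_\mu(\eta'\mu\in C\mid A)=1-\alpha$.
\item[(b)] Along any sequence of problems with $F$ fixed, $b\to0$, $\|\eta\|_\infty/b\to0$ and $\P(A)\to1$, the endpoints of $C$ are
\[
\eta'Y\pm\sigma\,\Phi^{-1}(1-\alpha/2)+o_P(1).
\]
\end{itemize}
\end{theorem}

\begin{proof}[Proof of part (a)]
Since $\eta$ is fixed, we may imagine that steps 1--3 are carried out whether or not $A$ occurs. Condition on $T=t$. Because $P_{t\eta_i}*Q_{t\eta_i}=K$, the variables $\eps_i$, $\zeta_i$ and $\omega_i-\zeta_i$ are independent, with laws $F$, $P_{t\eta_i}$ and $Q_{t\eta_i}$. Two facts follow.

First, $W-U$ is independent of $U$ given $T$, so $\P(A\mid T=t,U=u)=h(t,u)$. Second, by Lemma~\ref{lem:tilt}, the law of $U$ given $T=t$ has density $\exp\{t\,\eta'(u-\mu)-\Psi(t)\}$ with respect to the law of $\mu+Z$, where $Z\sim\Gamma^{\otimes n}$. That reference law depends on $\mu$ but not on $t$. Bayes' rule now gives~\eqref{eq:expfam}.

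The conditional law is continuous, so $\Pi(\eta'\mu)$ is uniform given $U$ and $A$. The family has a monotone likelihood ratio, so $\Pi$ is nondecreasing in $\theta$ and $C$ is an interval.
\end{proof}

Part (b) is proved in Appendix~\ref{app:eff}. It says that when the selection is nearly certain and no single observation dominates the contrast, we recover the full-data interval, while the selection noise also vanishes.

The family~\eqref{eq:expfam} is a one-parameter exponential family from which all $n-1$ nuisance parameters have disappeared. The theory of \citet{ls} therefore supplies a uniformly most powerful unbiased test among those based on the law of $T$ given $U$ and $A$. For Gaussian errors, $\Lambda=\sigma^2\delta_0$, no noise is added, and $U=Y+T\sigma^2\eta$. Letting $b\to\infty$ then recovers the saturated-model $z$-test of \citet{fst}.

\section{Selective Inference with an Unknown Error Law}\label{sec:unknown}

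In~\eqref{eq:model} with $\mu$ unrestricted, the data do not identify $F$. The Gaussian theory meets the same problem for $\sigma^2$ and usually assumes an outside estimate. The analogue here is a sample of $N$ \emph{controls}: independent draws from $F$, such as repeated measurements of a known standard, which the selection rule does not see.

Let $\mathcal F$ be the class of laws with mean zero and $\E\eps^{12}\le8^{-12}$. Any known bound on the twelfth moment takes this form after a change of units.

\begin{theorem}[The Price of Not Knowing $F$]\label{thm:unknown}
Let $\alpha\le0.1$ and $N\ge1$.
\begin{itemize}
\item[(a)] Let $K$ have density $k_4$. There is an interval of length at most $c_\alpha(1+\|\eta\|_1/\sqrt N)$ whose coverage given $(W,\eta)$ is at least $1-\alpha$, for every $F\in\mathcal F$, every $n$, every $\mu$ and every selection rule. The constant $c_\alpha$ depends only on $\alpha$.
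\item[(b)] For every $K$ there are $c_K>0$ and a cosine rule with the following property. Any interval with marginal coverage at least $1-\alpha$ for all $\mu$ and all $F\in\mathcal F$ has length at least $c_K\sqrt{n/N}-1$ with probability at least $1/2$, for some $\mu$ and $F$.
\end{itemize}
\end{theorem}

Appendix~\ref{app:unknown} has the proof. Since $\|\eta\|_1\le\sqrt n$, a number of controls proportional to $n$ is necessary and sufficient for bounded length. The lower bound uses only Gaussian errors. So, in order of magnitude, an entirely unknown law in $\mathcal F$ costs no more than an unknown Gaussian variance.

\section{Discussion}\label{sec:discussion}

Exact inference after arbitrary selection does not depend on Gaussian errors. It depends on adding noise of the right shape. The tails of $F$ determine whether an exact split exists, and the zeros of $\hF$ determine how much noise is needed. Corollary~\ref{cor:exact} works coordinate by coordinate, so its coverage statement also holds for independent errors with different known laws. It likewise covers autocorrelated errors that are a known invertible linear transformation of independent innovations, by applying it to the innovations.

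Several questions remain. Our general constructions are not tuned for constants, and we have not found the shortest intervals available at a given $v>v^*$. Theorem~\ref{thm:threshold} concerns independent additive noise and unrestricted $\mu$, and it leaves the case $v=v^*$ open. The carved test is optimal within the conditional family~\eqref{eq:expfam}, but we have not shown it to be optimal among all selective tests. Evaluating $h$ may be expensive when the selection event is rare, as it can be for randomized selection with Gaussian errors. Finally, when $\mu$ is sparse or smooth, it should be possible to replace the controls of Section~\ref{sec:unknown} by residuals.

\appendix

\section{Proof of Theorem~\ref{thm:carve}(b)}\label{app:eff}

Since $\P(A)\to1$, we may work without conditioning on $A$. Put
\[
\Delta=\eta'U-\Psi'(T)-\eta'Y=\sum_i\eta_i\{\zeta_i-\kappa'(T\eta_i)\}.
\]
By Lemma~\ref{lem:tilt}, given $T$ this has mean zero and variance at most $v_b\to0$, so $\Delta=o_P(1)$. The same lemma gives $\sigma^2\le\Psi''\le\sigma^2+v_b$ on $[-R,R]$. Since $R\to\infty$, we also have $R-|T|\to\infty$ in probability.

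Take the trial value $\eta'Y+d$ for $\theta$, and substitute $t=T+x$ in~\eqref{eq:expfam}. By Taylor's theorem, the density of $x$ is proportional to
\begin{equation}\label{eq:local}
\exp\big\{x(\Delta-d)-\tfrac12s(x)\,x^2\big\}\;h(T+x,U)\;1\{|T+x|\le R\},\qquad\sigma^2\le s(x)\le\sigma^2+v_b .
\end{equation}

We next show that the factor $h$ is negligible. Let $p(t\mid U)$ be the true conditional density of $T$ given $U$ alone, which is~\eqref{eq:expfam} with $h\equiv1$. Then
\[
\E\int\{1-h(t,U)\}\,p(t\mid U)\,dt=1-\P(A)\to0 .
\]
The density $p(T+x\mid U)$ is the normalization of~\eqref{eq:local} with $h\equiv1$ and $d=-\eta'\eps=O_P(1)$. So for each fixed $L$, the reciprocal of $\inf_{|x|\le L}p(T+x\mid U)$ is $O_P(1)$. It follows that
\[
\int_{-L}^{L}\{1-h(T+x,U)\}\,dx\to0\quad\text{in probability}.
\]

Now fix $d$. When $|\Delta|\le1$, the function~\eqref{eq:local} is dominated by $\exp\{(|d|+1)|x|-\sigma^2x^2/2\}$. It therefore converges in $L^1$, in probability, to $\exp(-dx-\sigma^2x^2/2)$. The normalized limit is the $N(-d/\sigma^2,1/\sigma^2)$ density, whose mass on $x\le0$ is $\Phi(d/\sigma)$. Thus $\Pi(\eta'Y+d)\to\Phi(d/\sigma)$ in probability for every $d$. Since $\Pi$ is nondecreasing and the limit is strictly increasing, the endpoints of $C$ converge as claimed. \qed

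\section{Proof of Theorem~\ref{thm:unknown}}\label{app:unknown}

\emph{Part (a).} Constants $c_1,c_2,\dots$ are uniform over $\mathcal F$. For $F\in\mathcal F$ we have $\E|\eps|\le1/8$, so $|\hF-1|\le1/4$ on $[-2,2]$. Define $\gamma_F$ by~\eqref{eq:gamma} with $\hK_1\equiv1$, and put $g_F=(\gamma_F*k_4)/k_4$. For any $\gamma$, the bound~\eqref{eq:slow}, Cauchy--Schwarz and Plancherel's identity give
\begin{equation}\label{eq:sob}
\sup\frac{|\gamma*k_4|}{k_4}\le\int\jb u^4|\gamma(u)|\,du\le c_1\|\widehat\gamma\|_{H^5},
\end{equation}
where $H^j$ is the Sobolev space of functions with $j$ square-integrable derivatives. The first six derivatives of $\hF$ are uniformly bounded, so $\sup|g_F|\le c_2$. The bound~\eqref{eq:condvar} is also uniform over $\mathcal F$. As in the proof of Theorem~\ref{thm:threshold}(a), it follows that
\begin{equation}\label{eq:oracle}
\Big|\sum_i\eta_i\{Y_i-g_F(\omega_i)\}-\eta'\mu\Big|\le c_3/\sqrt\alpha
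\end{equation}
with probability at least $1-\alpha/2$ given $(W,\eta)$.

Let $F_N$ be the empirical law of the controls, and put $\Delta=\|\hF_N-\hF\|_{H^6[-2,2]}$. For $j\le6$, the $j$th derivative of $\hF_N$ at any point is unbiased for that of $\hF$, with variance at most $\E\eps^{2j}/N$. So $\E\Delta^2\le c_4/N$.

The space $H^5[-2,2]$ is closed under products and embeds in the bounded functions. Taking reciprocals is Lipschitz on its bounded subsets of functions with modulus at least $1/2$. Hence there is $\Delta_0>0$ such that $\Delta\le\Delta_0$ implies
\[
|\hF_N|\ge\tfrac12\ \text{ on }[-2,2]\qquad\text{and}\qquad\|\widehat\gamma_{F_N}-\widehat\gamma_F\|_{H^5}\le c_5\Delta .
\]
In that case $\sup|g_{F_N}-g_F|\le c_1c_5\Delta$, by~\eqref{eq:sob}.

Suppose first that $2c_4/(\alpha N)\le\Delta_0^2$. Estimate $g_F$ by $\widetilde g=g_{F_N}$ if $|\hF_N|\ge1/2$ on $[-2,2]$, and by $\widetilde g=0$ otherwise. By Markov's inequality, with probability at least $1-\alpha/2$,
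\[
\sup|\widetilde g-g_F|\le c_6/\sqrt{\alpha N}.
\]
For the remaining values of $N$, take $\widetilde g=0$. The same bound then holds after enlarging $c_6$, because $\sup|g_F|\le c_2$. The controls are independent of $(W,\eta)$. Combining this bound with~\eqref{eq:oracle}, the interval
\[
\sum_i\eta_i\{Y_i-\widetilde g(\omega_i)\}\ \pm\ \frac{c_3+c_6\|\eta\|_1/\sqrt N}{\sqrt\alpha}
\]
has the required coverage.

\medskip
\emph{Part (b).} Choose $s_0>0$ with $N(0,s_0)\in\mathcal F$, and put $s_1=s_0(1-0.3/\sqrt N)$. Under $\P_j$, let $F=N(0,s_j)$ and draw the $\mu_i$ independently from $N(0,1-s_j)$. Then $Y\sim N(0,I_n)$ under both laws. The Kullback--Leibler divergence of the controls under $\P_1$ from those under $\P_0$ is at most $N(0.3/\sqrt N)^2/2=0.045$. By Pinsker's inequality, the observed data are within total variation distance $0.15$.

Choose $\xi>0$ with $\hK(\xi)\ne0$, and choose $\varphi$ so that $e^{i\varphi}\,\E[Y_1e^{i\xi W_1}]$ equals its modulus $\xi e^{-\xi^2/2}|\hK(\xi)|$. Since $\E_j[\eps_i\mid Y,W]=s_jY_i$, the cosine rule gives
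\[
\E_j[\eta'\eps]=\sqrt n\,s_j\,\xi e^{-\xi^2/2}\,|\hK(\xi)| .
\]
The two means differ by $c_K\sqrt{n/N}$, with $c_K=0.3\,s_0\,\xi e^{-\xi^2/2}|\hK(\xi)|$. The variance of $\eta'\eps$ is at most $s_0\le1/64$ under both laws. Lemma~\ref{lem:two} with $\sigma=1/8$ completes the proof. \qed

\end{document}
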